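\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\BB}{\mathbb B}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bA}{\mathbf A}
\newcommand{\bS}{\mathbf S}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Orth}{O}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Lie}{Lie}
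\DeclareMathOperator{\Sol}{Sol}

\begin{document}

\title{Every finitely presented group embeds in the fundamental group of a compactified Shimura variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, for large $n$, every non-uniform arithmetic lattice in $\SU(n,1)$ is commensurable with a congruence lattice $\Gamma$ for which the fundamental group of the toroidal compactification of $\BB^n/\Gamma$ contains all finitely presented groups. In particular, the fundamental group of a smooth projective model of a Shimura variety can have unsolvable word problem and need not be residually finite.
\end{abstract}

The fundamental group of a smooth compactification of a locally symmetric variety $D/\Gamma$ is a quotient of the lattice $\Gamma$. Generators for the kernel have been studied in increasing generality in~\cite{Sankaran} and~\cite{KS}. A list of generators does not, however, tell us what sort of group the quotient is.

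In the cases that are understood it is a very well behaved group. For modular curves it is a surface group. For irreducible non-uniform lattices of higher rank it is finite. For small enough neat lattices acting on the ball it is the fundamental group of a closed manifold of non-positive curvature. One might therefore expect the groups arising from congruence lattices, that is, from Shimura varieties, to form a tame class.

We show that this is not so: no condition on subgroups distinguishes them from arbitrary finitely presented groups. The precise statement is Theorem~\ref{thm:main}. The examples are quotients, by finite $2$-groups, of Picard modular varieties of principal level $2^k$. They exist over every imaginary quadratic field and in every sufficiently large dimension.

\section{Background}\label{sect:background}

Let $E$ be an imaginary quadratic field, $V$ a Hermitian space over $E$ of signature $(n,1)$ with $n\ge 2$, and $\cL\subset V$ an $\cO_E$-lattice. The group $\SU(\cL)$ acts on the ball $D=\BB^n$. Up to conjugacy and commensurability, these groups are all the non-uniform arithmetic lattices in $\SU(n,1)$: see~\cite[Chapter~18]{Morris}. A subgroup $\Gamma<\SU(\cL)$ is a \emph{congruence lattice} if it contains the kernel of reduction modulo some positive integer, and then $D/\Gamma$ is a connected Shimura variety.

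We write $(D/\Gamma)^*$ for the Baily--Borel compactification, which adds one point at each cusp, and $(D/\Gamma)'$ for the toroidal compactification~\cite{AMRT}. The latter has only quotient singularities. By~\cite[Section~7]{Kollar}, its fundamental group is therefore that of any smooth projective variety birational to $D/\Gamma$.

For any group $H$ we denote by $\Phi(H)$ the subgroup generated by the elements of finite order. For a lattice $\Gamma$ as above we denote by $\Psi(\Gamma)$ the subgroup generated by $\Phi(\Gamma)$ and the stabilisers of the cusps. Armstrong's theorem~\cite{Armstrong} and van Kampen's theorem give
\begin{equation}\label{eq:sandwich}
\Gamma/\Phi(\Gamma)=\pi_1(D/\Gamma)\longrightarrow\pi_1\big((D/\Gamma)'\big)\longrightarrow\pi_1\big((D/\Gamma)^*\big)=\Gamma/\Psi(\Gamma),
\end{equation}
the composite being the natural projection. The middle group is the subject of the work of Sankaran~\cite{Sankaran} and of Kasparian and Sankaran~\cite{KS}, which is our starting point. For the last group see also~\cite{JMSS}. We shall need only~\eqref{eq:sandwich}.

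Hummel and Schroeder~\cite{HS} constructed metrics of non-positive curvature on $(D/\Gamma)'$ for small enough neat $\Gamma$. Eyssidieux~\cite{Eyssidieux} studied the groups $\pi_1((D/\Gamma)')$ and their orbifold versions, with questions of linearity and residual finiteness in view. Projective manifolds with non-residually finite fundamental group were first found by Toledo~\cite{Toledo}, but we know of no earlier example that is a compactification of a Shimura variety. Since K\"ahler groups satisfy many restrictions~\cite{ABCKT}, one cannot hope to obtain every finitely presented group as the whole of $\pi_1((D/\Gamma)')$.

The closest precedent is in real hyperbolic geometry. Panov and Petrunin~\cite{PP} showed that every finitely presented group is of the form $H/\Phi(H)$ for a subgroup $H$ of finite index in the reflection group of the right-angled dodecahedron. Kapovich~\cite{Kapovich} used this to construct singular projective surfaces with prescribed fundamental group. Their subgroups come from the abundant finite coverings of real hyperbolic orbifolds and are subject to no congruence condition. There is no reason for such a covering to extend to a ball quotient.

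Our main result, Theorem~\ref{thm:main}, is that for any finitely presented group $G$, and any $V$ of large enough dimension, there is a congruence lattice $\Gamma$ such that $G$ embeds in all three groups in~\eqref{eq:sandwich}. The proof has two independent parts. First we embed $G$ in $H/\Phi(H)$, where $H$ is an explicit \emph{congruence} subgroup of level~$4$ in an orthogonal group over $\QQ(\sqrt5)$ (Proposition~\ref{prop:real}). Then we place $H$ inside $\SU(\cL)$ and let $\Gamma$ be its product with the principal congruence subgroup of level $2^k$. We show that $H\cap\Psi(\Gamma)=\Phi(H)$ for large $k$ (Theorem~\ref{thm:injective}).

Several ideas are borrowed. That groups presented by linear equations in commuting involutions contain all finitely presented groups is a theorem of Slofstra~\cite{Slofstra}. We need a special form of this, which we prove by the branched covering argument of Leary~\cite{Leary}. The quadratic form we use is that of Bugaenko~\cite{Bugaenko}, and the map to a Coxeter group defined by crossing walls is in the spirit of~\cite{BHW}. Embeddings by restriction of scalars are studied in~\cite{BBKS}. Coulon~\cite{Coulon} applied small cancellation theory to real hyperbolic sublattices of $\SU(n,1)$, killing a deep subgroup of finite index. We have to kill overlapping finite groups instead, and for that we prove a local-to-global principle modelled on those of Delzant and Gromov~\cite{DG} and Papasoglu~\cite{Papasoglu}.

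The paper is arranged as follows. Section~\ref{sect:real} constructs $H$. Section~\ref{sect:bounded} contains the local-to-global principle, and Section~\ref{sect:level} applies it to ball quotients of high level. Section~\ref{sect:pi1} proves the main theorem and lists some consequences.

\section{Real hyperbolic lattices}\label{sect:real}

Fix a finitely presented group $G$. Choose a finite connected $2$-dimensional simplicial complex $K$ with $\pi_1(K)=G$ in which every edge lies in a triangle. After a barycentric subdivision we may assume that $K$ is a flag complex.

\subsection{A group generated by involutions}\label{subsect:involutions}

Let $\Sol(K)$ be the group with one generator $x_\eps$ for each unoriented edge $\eps$ of $K$, and relations
\[
x_\eps^2=1,\qquad x_\eps x_{\eps'}x_{\eps''}=1\quad\text{if $\eps,\eps',\eps''$ are the sides of a triangle.}
\]
Let $K^0$ be the set of vertices and let $\partial\eps\in\FF_2^{K^0}$ be the sum of the ends of $\eps$. Then $x_\eps\mapsto\partial\eps$ defines a homomorphism, whose kernel we call $\Sol_0(K)$.

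\begin{lemma}\label{lem:solution}
The map sending an edge loop $\eps_1\cdots\eps_m$ to $x_{\eps_1}\cdots x_{\eps_m}$ is an injective homomorphism $G\to\Sol_0(K)$.
\end{lemma}

\begin{proof}
Only the injectivity is not immediate from the relations. Let $Z\subset[0,1]^{K^0}$ be the union of those faces whose varying coordinates form a simplex of $K$. It is a connected cube complex in which every vertex has link $K$. Call a vertex even or odd according to the sum of its coordinates, and let $Z^\circ$ be the complement of the odd vertices.

Complete the universal cover $\widetilde{Z^\circ}$ to a cube complex $\widehat Z$, by adding one vertex for each component of the preimage of a small punctured neighbourhood of an odd vertex. Then $\widehat Z$ is simply connected. The link $K_z$ of an added vertex $z$ is a connected covering of $K$, and the other links are copies of $K$. All links are thus flag complexes, so $\widehat Z$ is CAT(0) by Gromov's criterion~\cite[Chapter~II.5]{BH}. Geodesic projection retracts $\widehat Z\setminus\{z\}$, and hence $\widetilde{Z^\circ}$, onto a small sphere about $z$. Therefore $K_z$ is the universal cover of $K$.

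Let $x_\eps$ act on the even vertices of $\widehat Z$, by sending $y$ to the opposite corner of the unique square at $y$ with directions $\eps$. The relations hold, the second inside a $3$-cube, so we obtain a right action of $\Sol(K)$. The vertices $p$ of $K_z$ correspond bijectively to the neighbours $y(p)$ of $z$. If $pq$ is an edge of $K_z$ over $\eps$, then $y(p)x_\eps=y(q)$. An essential loop in $K$ lifts to a path in $K_z$ with distinct ends, so its image acts non-trivially.
\end{proof}

\subsection{Roots and walls}\label{subsect:roots}

Let $I$ be the set of pairs $(\tau,\eps)$, with $\tau$ a triangle of $K$ and $\eps$ a side of $\tau$, and put $N=|I|$. We make $I$ into a graph $\cG$. The three pairs with a given $\tau$ form a \emph{triple}, and we join them to one another. The pairs with a given $\eps$ are arranged in some order and consecutive ones are joined. We call these latter edges \emph{connectors}. Each $i\in I$ lies on at most two connectors.

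Apart from the triples, every cycle in $\cG$ has length at least~$6$. Indeed, such a cycle contains edges of both kinds. Two triangles of $K$ have at most one side in common, so both $\tau$ and $\eps$ must change at least three times along it.

Put $\phi=(1+\sqrt5)/2$, $F=\QQ(\phi)$ and $\cO=\ZZ[\phi]$, and let $\sigma$ be the non-trivial automorphism of $F$. Let $L$ be the free $\cO$-module with basis $\be_0$ and $\be_i$, $i\in I$, equipped with the unimodular form
\[
\ip xy=-\phi x_0y_0+\sum_{i\in I}x_iy_i .
\]
The form has signature $(N,1)$, and its conjugate by $\sigma$ is positive definite. So $\Orth(L)$ acts properly on the real hyperbolic space $\HH^N$ of negative lines.

Let $\Delta\subset L$ consist of the following \emph{roots}:
\begin{align*}
v_i&=\be_0+\phi\be_i &&\text{for $i\in I$},\\
w_{il}&=\phi(\be_0+\be_i+\be_l)&&\text{for each connector $\{i,l\}$},\\
u_i&=\phi^2(\be_0+\be_i)+\phi(\be_j+\be_k)&&\text{for $i$ in the triple $\{i,j,k\}$}.
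\end{align*}
Each has norm~$1$, and they are distinct modulo $2L$. Using $\phi^2=\phi+1$ one finds the following possible products of two distinct roots, according to how their indices overlap.
\[
\begin{array}{c|ccc}
 & v & w & u\\ \hline
v & -\phi & 0,\ -\phi^2 & 0,\ -\phi,\ -\phi^3\\
w & & -\phi,\ -\phi^3 & -\phi^2,\ -\phi^3,\ -\phi^4\\
u & & & 0,\ -\phi^5
\end{array}
\]
The orthogonal pairs are $\{v_i,w_{il}\}$, $\{u_i,v_i\}$, and $\{u_i,u_j\}$ with $i,j$ in one triple. All other products are units, so two roots that are orthogonal modulo~$2$ are orthogonal.

Let $W$ be the right-angled Coxeter group generated by involutions $s_a$, $a\in\Delta$, in which $s_a$ and $s_b$ commute when $\ip ab=0$. Sending $s_a$ to the reflection $x\mapsto x-2\ip xa a$ defines a homomorphism $\iota\colon W\to\Orth(L,2)$, where $\Orth(L,2)$ is the kernel of reduction modulo~$2$.

\begin{lemma}\label{lem:retraction}
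There is a homomorphism $r\colon\Orth(L,2)\to W$ with $r\iota=\mathrm{id}$ and with the following property. If $y_1,\dots,y_m\in L$ are orthonormal and $y_j\equiv a_j \bmod 2L$ with $a_j\in\Delta$, then $r$ sends the product of the reflections in the $y_j$ to a conjugate of $s_{a_1}\cdots s_{a_m}$.
\end{lemma}

\begin{proof}
A \emph{wall of colour} $a\in\Delta$ is a hyperplane $y^\perp\subset\HH^N$, where $y\in L$ has norm $1$ and $y\equiv a\bmod 2L$. The walls form a locally finite family. The group $\Orth(L,2)$ permutes them and preserves their colours.

If $0\ne t\in\cO$ and $|t^\sigma|<1$ then $|t|\ge\phi$: otherwise $|tt^\sigma|<2$, and $t$ would be a unit with $1<|t|<\phi$. By the Cauchy--Schwarz inequality for the conjugate form, this applies to any non-zero product of normals to distinct walls. Hence two walls are either orthogonal or at distance at least $d_0$, where $\cosh d_0=\phi$. Orthogonal walls have orthogonal colours.

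To a path in general position we attach the product of the $s_a$ over the colours of the walls that it crosses, in order. A generic homotopy changes this word only by the relations of $W$, so its value depends only on the ends of the path. The point $o=[\be_0]$ lies on no wall, since $a_0$ is a unit for all $a\in\Delta$. Define $r(\gamma)$ by a path from $o$ to $\gamma o$. This is a homomorphism, and moving the base point changes it by a conjugation.

For a wall $y^\perp$ we have $(y_0^\sigma)^2\le\phi$. The remark above, with $t=\phi y_0$, gives $|y_0|\ge1$. Thus
\[
\cosh^2d(o,y^\perp)=1+\phi y_0^2\ge\phi^2 ,
\]
and every wall is at distance at least $d_0$ from the orbit of $o$. On the other hand, for $a\in\Delta$,
\[
\cosh^2d(o,a^\perp)\le1+\phi^5<\phi^6=\cosh^2 2d_0 .
\]
The segment from $o$ to $\iota(s_a)o$ has its midpoint on $a^\perp$ and has length less than $4d_0$, so it meets no wall disjoint from $a^\perp$. Nor does it meet a wall $y^\perp$ orthogonal to $a^\perp$, because $\ip y{\be_0+ta}=\ip y{\be_0}\ne0$ for all $t$. So $r\iota(s_a)=s_a$.

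For the last assertion, note that a general point of $y_1^\perp\cap\dots\cap y_m^\perp$ lies on no other wall. Indeed, the normal to such a wall would be both orthogonal to the $y_j$ and in their span. Move the base point close to this point. The relevant path then crosses each $y_j^\perp$ once and crosses nothing else.
\end{proof}

\subsection{Reduction modulo 2}\label{subsect:mod2}

For $S\subseteq\Delta$ let $M_S$ be the endomorphism $x\mapsto\sum_{a\in S}\ip xa a$ of $L$. The next lemma allows us to control torsion by a congruence condition.

\begin{lemma}\label{lem:idempotent}
If $M_S^2\equiv M_S\bmod 2$, then the roots in $S$ are mutually orthogonal.
\end{lemma}

\begin{proof}
We work over $\cO/2\cO=\FF_4$ and write $\omega$ for the image of $\phi$. The basis $\mathbf f=\phi\be_0$, $\be_i$ is orthonormal, and
\[
v_i=\omega^2\mathbf f+\omega\be_i,\quad w_{il}=\mathbf f+\omega(\be_i+\be_l),\quad u_i=\omega\mathbf f+\omega^2\be_i+\omega(\be_j+\be_k).
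\]
The matrix of $M_S$ is $M=BB^{\mathsf T}$, where the columns of $B$ are the elements of $S$. It suffices to prove that $S$ is linearly independent, since then $M^2=M$ implies $B^{\mathsf T}B=1$.

Let $\alpha_i,\beta_i\in\FF_2$ record whether $v_i\in S$ and whether $u_i\in S$. Let $d_i\in\FF_2$ be the parity of the number of $w_{il}$ in $S$. Write $b_i$ for the entry of $M$ in position $(\mathbf f,\be_i)$. For a triple $\{i,j,k\}$ we have
\begin{align*}
b_i&=\alpha_i+\omega d_i+\beta_i+\omega^2(\beta_j+\beta_k),\\
M_{ii}&=\omega^2(\alpha_i+d_i+\beta_j+\beta_k)+\omega\beta_i,\\
M_{ij}&=\beta_i+\beta_j+\omega^2\beta_k .
\end{align*}
If $i$ and $l$ lie in different triples, then $M_{il}$ is $\omega^2$ when $w_{il}\in S$ and is $0$ otherwise. The hypothesis gives
\begin{equation}\label{eq:idempotent}
b_ib_l+\sum_{m\in I}M_{im}M_{ml}=M_{il}\qquad(i,l\in I).
\end{equation}

Consider the subgraph of $\cG$ with vertex set $I$ whose edges are those $\{i,l\}$ with $M_{il}\neq0$. For the rest of the proof, adjacency and distance refer to this subgraph. A triple on which $\beta$ is not identically zero is connected in it, so $S$ is partitioned into subsets $S_C$ indexed by the components $C$. By~\eqref{eq:idempotent}, $b_ib_l=0$ when $i$ and $l$ are at distance at least $3$, possibly infinite. At distance $2$ we have $b_ib_l\ne0$, because $\cG$ has no $4$-cycles. Applied to a geodesic of length $3$ these statements contradict each other, so every component has diameter at most~$2$.

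We claim that if $S_C\neq\emptyset$, then $S_C$ is linearly independent and $b$ does not vanish identically on $C$. There can then be only one such component, and the lemma follows.

We begin with a calculation. Suppose that $\{m,j,k\}$ is a triple on which $\beta$ is non-zero, with $\beta_j=\beta_k$ and $d_j=d_k=0$. Then~\eqref{eq:idempotent} for $(j,k)$ reads
\[
\alpha_j\alpha_k+c(\alpha_j+\alpha_k)=0,
\]
where $c=1,\omega,\omega^2$ for $(\beta_m,\beta_j)=(1,0),(0,1),(1,1)$ respectively. In each case
\begin{equation}\label{eq:triple}
\alpha_j=\alpha_k=0\quad\text{and}\quad b_j\neq0 .
\end{equation}
Note also that $v_m,u_m,u_j,u_k$ are independent, their Gram determinant being~$1$.

If $C$ contains no connector, there are two possibilities. It may be a single index $m$, with $S_C=\{v_m\}$ and $b_m=1$. Otherwise it is a triple on which $\beta$ is non-zero. We can name its elements so that $\beta_j=\beta_k$, and~\eqref{eq:triple} proves the claim.

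Suppose that $C$ contains a connector. Since no cycle of length less than $6$ passes through it and $C$ has diameter at most $2$, one of its ends has no other neighbour. Let $m$ be the other end and $\{m,j,k\}$ its triple. Every other element of $C$ is adjacent to $m$. So $C$ consists of $m$, one or two leaves $l$ joined to $m$ by connectors and, if $\beta$ is non-zero on the triple, $j$ and $k$. In the latter case $d_j=d_k=0$. For a leaf, $b_l=\alpha_l+\omega\ne0$ and $M_{ll}=\omega^2(\alpha_l+1)$. It remains to prove independence.

Assume that $\alpha_l=1$ for some leaf $l$. If $j,k\in C$, then~\eqref{eq:idempotent} for $(l,j)$ gives $b_j=M_{mj}$, that is, $\alpha_j+\omega\beta_m=0$. So $\beta_m=\alpha_j=0$, and likewise $\alpha_k=0$. If $j,k\notin C$ then again $\beta_m=0$. Now~\eqref{eq:idempotent} for $(l,m)$ gives $1=b_m+M_{mm}=\omega\alpha_m+d_m$. Hence $\alpha_m=0$ and there is only one leaf. So $S_C\subseteq\{v_l,w_{lm},u_j,u_k\}$. This set is independent, as one sees by looking first at the coordinates $j$ and $k$.

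Assume finally that $b_l=\omega$ for every leaf. Two leaves would give $\omega^2=\omega^4$ in~\eqref{eq:idempotent}, so there is only one. If $j,k\in C$, then~\eqref{eq:idempotent} for $(l,j)$ gives $b_j=\omega M_{mj}$. Comparing coefficients of $\omega$ in the basis $1,\omega$ of $\FF_4$ shows that $\beta_j=\beta_k$, so~\eqref{eq:triple} applies. In any case $S_C\subseteq\{w_{lm},v_m,u_m,u_j,u_k\}$, which is independent because only $w_{lm}$ involves $\be_l$.
\end{proof}

\subsection{A congruence subgroup}\label{subsect:H}

Each root $a$ determines an edge $\eps(a)$ of $K$: it is the second entry of $i$ for $a=u_i$, $v_i$ or $w_{il}$. The assignment $s_a\mapsto x_{\eps(a)}$ defines a surjection $\lambda\colon W\to\Sol(K)$. Comparing presentations, we see that $\Ker\lambda$ is normally generated by the involutions
\begin{equation}\label{eq:relators}
s_{u_i}s_{v_i},\qquad s_{v_i}s_{w_{il}},\qquad s_{u_i}s_{u_j}s_{u_k}\quad(\{i,j,k\}\text{ a triple}).
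\end{equation}

Let $\cC$ be the set of those $S\subseteq\Delta$ with $\sum_{a\in S}\partial\eps(a)=0$. It is closed under symmetric difference. Its non-empty members consisting of mutually orthogonal roots are exactly the sets of roots appearing in the words~\eqref{eq:relators}. Put
\begin{equation}\label{eq:H}
H=\{\gamma\in\Orth(L)\mid \gamma\equiv1+2M_S\bmod 4\ \text{ for some }S\in\cC\}.
\end{equation}
This is a subgroup of finite index in $\Orth(L,2)$, and it is infinite because $W$ is.

\begin{proposition}\label{prop:real}
The group $G$ embeds in $H/\Phi(H)$.
\end{proposition}

\begin{proof}
Let $W_0=\lambda^{-1}(\Sol_0(K))$. The roots occurring an odd number of times in a word for $w\in W_0$ form a set $S\in\cC$, and $\iota(w)\equiv1+2M_S\bmod4$. So $\iota(W_0)\subseteq H$. As $\Ker\lambda$ lies in $W_0$ and is generated by involutions, $\iota$ induces a homomorphism $\Sol_0(K)\to H/\Phi(H)$. We shall show that $\lambda r$ kills $\Phi(H)$. Since $\lambda r\iota=\lambda$, that homomorphism is then injective, and Lemma~\ref{lem:solution} completes the proof.

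Let $\gamma\in H$ have finite order, with $\gamma\equiv1+2M_S\bmod 4$ and $S\in\cC$. Then $\gamma^2\equiv1\bmod4$, so $\gamma^2=1$ by Minkowski's lemma. Thus $P=(1-\gamma)/2$ is the projection of $L$ onto an orthogonal direct summand $L'$, and $P\equiv M_S\bmod2$. By Lemma~\ref{lem:idempotent}, $S$ is empty or is one of the sets in~\eqref{eq:relators}. The vectors $Pa$, for $a\in S$, are congruent to $a$ modulo $2L$ and give a basis of $L'/2L'$. In particular $L'$ is unimodular of rank $|S|\le3$.

The Gram determinant of the $Pa$ is $1$ modulo $4$. Every element of $\cO$ prime to $2$ is congruent to a unit modulo $2$, so its square is congruent to the square of a unit modulo $4$. Hence $L'$ has a basis whose Gram determinant is a unit congruent to $1$ modulo $4$. The only such units are the powers of $\phi^6$, which are positive. As $L$ has just one negative direction, $L'$ is totally positive definite.

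Next, $L'$ has an orthonormal basis. The element $\phi\sqrt5$ is a totally positive generator of the different. So $\mathrm{Tr}_{F/\QQ}\big(\ip xy/\phi\sqrt5\big)$ makes $L'$ into a positive definite unimodular $\ZZ$-lattice of rank at most $6$. If $L'\neq 0$, this lattice contains a vector $x$ of norm $1$. Since $\mathrm{Tr}_{F/\QQ}\big((p+q\phi)/\phi\sqrt5\big)=p$, we have $\ip xx=1+q\phi$, and total positivity forces $q=0$ or $1$. Then $x$ or $\phi^{-1}x$ has norm $1$ in $L$. Split it off and repeat.

Let $y$ belong to this basis. Write $y\equiv\sum_{a\in S}c_aa\bmod 2L$ with $c_a\in\{0,1,\phi,\phi^2\}$, and let $n_j$ be the number of $c_a$ equal to $\phi^j$. Then
\[
1=\ip yy\equiv n_0+n_1(1+\phi)+n_2(2+3\phi)\pmod 4,\qquad n_0+n_1+n_2\le3 .
\]
The only solution is $n_0=1$, $n_1=n_2=0$. So the orthonormal basis reduces to $S$ modulo $2L$. Now $\gamma$ is the product of the reflections in its members, so by Lemma~\ref{lem:retraction} $r(\gamma)$ is trivial or conjugate to one of the words~\eqref{eq:relators}. Hence $\lambda r(\gamma)=1$.
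\end{proof}

\section{Bounded subgroups}\label{sect:bounded}

In this section $\Gamma$ is any group acting on a connected $\delta$-hyperbolic graph $X$, not necessarily locally finite. We call a subgroup or an element of $\Gamma$ \emph{bounded} if it has bounded orbits.

We use three standard facts, for which see~\cite[Chapters~III.H and III.$\Gamma$]{BH} and \cite[Chapters~5, 6 and~9]{CDP}. There are positive integers $\rho$ and $C_0$, depending only on $\delta$, with the following properties.
\begin{itemize}
\item[(i)] A bounded subgroup has an orbit of vertices of diameter at most $\rho$.
\item[(ii)] If $\gamma$ is bounded and $x$ is a vertex, then a vertex nearest to the middle of a geodesic from $x$ to $\gamma x$ is moved at most $\rho$ by $\gamma$.
\item[(iii)] A closed chain of $\ell\ge3$ vertices, with consecutive ones at distance at most $\rho$, bounds a triangulated disc with at most $C_0\ell$ triangles, whose vertices are mapped to $X$ so that adjacent ones are at distance at most $\rho$.
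\end{itemize}
The last of these is the linear isoperimetric inequality in the Rips complex.

\subsection{Labelled graphs}\label{subsect:labelled}

We consider finite connected graphs embedded in the $2$-sphere, allowing loops and multiple edges. A \emph{labelling} assigns a vertex $x_p$ of $X$ to each vertex $p$, and an element $\gamma_e\in\Gamma$ to each oriented edge $e$ from $p$ to $q$. We require that reversing $e$ inverts $\gamma_e$, and that $d(x_p,\gamma_ex_q)\le\rho$.

The \emph{holonomy} of a closed path is the product of its labels. A closed path of length $\ell$ based at $p$ has holonomy moving $x_p$ at most $\ell\rho$. We may replace $x_p$ by $gx_p$ if we adjust the labels of the edges at $p$ accordingly. This changes holonomies only by conjugation.

\begin{lemma}\label{lem:cap}
There is $C=C(\delta)$ such that any labelled circle of length $\ell\ge1$ with bounded holonomy $\gamma$ is the boundary of a labelled disc of the following kind. It has at most $C\ell$ faces, each with at most three sides. One face has holonomy conjugate to $\gamma$ and the others have trivial holonomy.
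\end{lemma}

\begin{proof}
Cut the circle at a vertex and adjust the labels so that they are all trivial. We obtain a chain in $X$ from some $x$ to $\gamma x$, with $\ell$ steps of length at most $\rho$. By~(ii) there is a chain $c$, with between $1$ and $\ell$ such steps, from $x$ to a vertex $z$ with $d(z,\gamma z)\le\rho$. Follow the first chain, then $\gamma c$, then one step from $\gamma z$ to $z$, and then $c$ backwards. Fill this closed chain by~(iii), using at most $C_0(3\ell+1)$ triangles, and give all edges the trivial label. Now glue $c$ to $\gamma c$ by means of $\gamma$. The result is a labelled annulus bounded by the given circle and by a single loop labelled $\gamma^{\pm1}$. Fill that loop with one face.
\end{proof}

\subsection{A local-to-global principle}\label{subsect:localglobal}

We need a consequence of the planar separator theorem~\cite{LT}. For each $\eta>0$ there is $\kappa$ such that any planar graph with $\nu$ vertices, all of degree at most $3$, can be cut into components with at most $\kappa$ vertices by deleting at most $\eta\nu$ edges. By averaging, one of these components $\Pi$ is joined to the rest of the graph by at most $2\eta|\Pi|$ edges.

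\begin{theorem}\label{thm:localglobal}
There is an integer $R=R(\delta)\ge\rho$ with the following property. Suppose that
\begin{itemize}
\item[(a)] for every vertex $x$, the elements $\gamma\in\Gamma$ with $d(x,\gamma x)\le R$ generate a bounded subgroup; and
\item[(b)] $\cN\subseteq\Gamma$ is a conjugation-invariant set of bounded elements whose intersection with each bounded subgroup is a subgroup.
\end{itemize}
Then every bounded element of the group generated by $\cN$ belongs to $\cN$.
\end{theorem}

\begin{proof}
Take $\eta=1/(3C)$, the corresponding $\kappa$, and $R=6\kappa\rho$. Call a face or a closed path \emph{bad} if its holonomy is not in $\cN$. By~(b) this does not depend on base point or orientation, and trivial holonomy is not bad.

Suppose that $g=n_1\cdots n_m$ is bounded, with $n_j\in\cN$ but $g\notin\cN$. Draw a bouquet of $m$ circles on the sphere. Subdivide and label them so that their holonomies are the $n_j$ and the remaining face has holonomy $g^{-1}$. Filling each face by Lemma~\ref{lem:cap}, we obtain a labelled graph in which all faces have at most three sides and exactly one face is bad. Choose a labelled graph with these two properties and with as few faces as possible.

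Its dual graph is planar of degree at most $3$. So there is a set $\Pi$ of at most $\kappa$ faces, connected in the dual graph, which is separated from the other faces by fewer than $|\Pi|/C$ edges. Let $U_1,\dots,U_s$ be the components of the complement of $\Pi$ in the dual graph (possibly $s=0$). Both $U_j$ and its complement are connected, so the faces in $U_j$ form a disc bounded by a simple closed path $c_j$. The length $\ell_j$ of $c_j$ satisfies $C\ell_j<|\Pi|$.

Let $\Theta$ be the connected graph formed by the sides of the faces in $\Pi$. Its faces are those in $\Pi$ and the discs $U_j$. It has at most $3\kappa$ edges, so its fundamental group is generated by loops of length at most $6\kappa$. By~(a), its holonomy group $J$ is bounded. By~(b), $\cN\cap J$ is a normal subgroup of $J$. The product of suitable conjugates of the boundaries of all the faces of $\Theta$ is trivial in $\pi_1(\Theta)$. Reading this relation in $J/(\cN\cap J)$, we see that $\Theta$ cannot have exactly one bad face.

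On the other hand, $c_j$ has bounded holonomy, so we may close up $U_j$ to a sphere using Lemma~\ref{lem:cap}. This sphere has at most $|U_j|+C\ell_j<|U_j|+|\Pi|$ faces. By minimality it does not have exactly one bad face. Therefore $c_j$ is bad if and only if $U_j$ contains the bad face of the original graph. It follows that $\Theta$ has exactly one bad face, which is a contradiction.
\end{proof}

\section{Ball quotients of high level}\label{sect:level}

We return to $\Gamma_0=\SU(\cL)$ acting on $D=\BB^n$. We give $\Gamma_0$ the $2$-adic topology, defined by the principal congruence subgroups $\Gamma_0(2^k)$, and we use a bar to denote closure in $\GL(\cL\otimes\ZZ_2)$. Throughout this section $H<\Gamma_0$ is any subgroup such that
\begin{itemize}
\item[(H1)] $H$ is infinite and closed in $\Gamma_0$;
\item[(H2)] no parabolic element of $\Gamma_0$ is conjugate in $\overline{\Gamma_0}$ to an element of $\overline H$.
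\end{itemize}
For $k\ge1$ we put $\Gamma_k=H\Gamma_0(2^k)$. These form a decreasing sequence of congruence lattices with intersection $H$. By a \emph{subspace} of $D$ we mean a complete connected totally geodesic real submanifold of positive dimension.

\subsection{Closed subgroups}\label{subsect:closed}

\begin{lemma}\label{lem:closed}
Let $A<\Gamma_0$ be an infinite closed subgroup without parabolic elements. Then $A$ preserves a subspace $Y(A)$ and acts cocompactly on it.
\end{lemma}

\begin{proof}
The group $A$ is virtually torsion free, so it contains a loxodromic element. If $A$ is elementary we take the axis of that element. Otherwise let $\bA$ be the identity component of the Zariski closure of $A$ in the $\QQ$-group $\SU(V)$. Since $\bA(\RR)$ fixes no point of $\partial D$, the group $\bA$ is reductive. Its derived group $\bS$ is semisimple, and $\bS(\RR)$ is not compact because $A$ contains a discrete non-abelian free group.

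The closure of $A\cap\bA(\QQ)$ in $\bA(\QQ_2)$ is a compact $2$-adic Lie group, all of whose open subgroups are Zariski dense in $\bA$. So the algebraic hull of its Lie algebra $\mathfrak a$ is $\Lie\bA(\QQ_2)$. By a theorem of Chevalley~\cite[Corollary~7.9]{Borel}, a Lie algebra and its algebraic hull have the same derived algebra, so $\mathfrak a\supseteq\Lie\bS(\QQ_2)$. Thus $\overline A$ contains an open subgroup of $\bS(\QQ_2)$. As $A$ is closed, it contains a subgroup of finite index in $\Gamma_0\cap\bS(\QQ)$.

Hence $A_1=A\cap\bS(\RR)^\circ$ is an arithmetic lattice in $\bS(\RR)^\circ$. It has no non-trivial unipotent elements, so it is cocompact by Godement's criterion~\cite[Chapter~5]{Morris}. By the Karpelevich--Mostow theorem~\cite{Mostow}, $\bS(\RR)^\circ$ has a totally geodesic orbit $Y$ in $D$. Then $A_1$ acts cocompactly on $Y$ and has limit set $\partial Y$. Since $A$ normalises $A_1$, it preserves $\partial Y$ and hence $Y$.
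\end{proof}

Note that $\partial Y(A)$ is the limit set of $A$. So $Y(A)$ contains every subspace on which some subgroup of $A$ acts cocompactly.

For $x\in D$ and $s>0$, let $\Gamma_k(x,s)$ be the subgroup generated by the $\gamma\in\Gamma_k$ with $d(x,\gamma x)\le s$. We say that a subspace $Y$ is \emph{$h$-small} (for $\Gamma_k$) if the quotient of $Y$ by its stabiliser in $\Gamma_k$ has diameter at most $h$. In that case, for any $y\in Y$, the stabiliser is generated by elements that move $y$ at most $3h$.

\begin{lemma}\label{lem:uniform}
Let $\Omega\subset D$ be compact and let $s>0$. There is $h=h(\Omega,s)>0$ such that for all sufficiently large $k$ and all $x\in\Gamma_0\Omega$ the following holds. Either $\Gamma_k(x,s)$ is finite, or its closure $A$ in $\Gamma_0$ has no parabolic elements and $Y(A)$ is $h$-small.
\end{lemma}

\begin{proof}
The set $T$ of elements of $\Gamma_0$ that move some point of $\Omega$ at most $s$ is finite. The generating set of $\Gamma_k(x,s)$ is $\Gamma_0$-conjugate to a subset of $T$. Call $T'\subseteq T$ \emph{persistent} if it is $\Gamma_0$-conjugate into $\Gamma_k$ for every $k$. For large $k$, only persistent subsets occur.

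By compactness of $\overline{\Gamma_0}$, a persistent $T'$ is conjugate in $\overline{\Gamma_0}$ into $\overline H$. The same is then true of the closed subgroup $A'<\Gamma_0$ that it generates. By~(H2), $A'$ has no parabolic elements, so Lemma~\ref{lem:closed} applies if $A'$ is infinite. Let $h$ exceed the diameters of the finitely many quotients $Y(A')/A'$. Since $\Gamma_k$ is closed it contains $A$, and the lemma follows.
\end{proof}

\subsection{A separated family of convex sets}\label{subsect:family}

Fix a $\Gamma_0$-invariant family of disjoint closed horoballs, one at each cusp. Let $\cB(s)$ be the family obtained by shrinking each of them by a distance $s$. Distinct members of $\cB(s)$ are at least $2s$ apart. There is a compact set $\Omega(s)$ whose $\Gamma_0$-translates cover the complement of their union.

If $x$ lies in a member of $\cB(s)$, then $\Gamma_k(x,s)$ preserves that member and so has no loxodromic elements. In particular, an $h$-small subspace meets no member of $\cB(3h)$.

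\begin{proposition}\label{prop:family}
Let $R>0$. For all sufficiently large $k$ there is a $\Gamma_k$-invariant family $\cY$ of convex subsets of $D$ with the following properties.
\begin{itemize}
\item[(1)] It consists of one horoball at each cusp, together with subspaces on which their stabilisers in $\Gamma_k$ act cocompactly.
\item[(2)] Distinct members are at distance greater than $3R$.
\item[(3)] For each $x\in D$, the group $\Gamma_k(x,R)$ is finite or preserves a member of $\cY$.
\item[(4)] One of the subspaces in $\cY$ has stabiliser exactly $H$.
\end{itemize}
\end{proposition}

\begin{proof}
We define constants $h_1\le\dots\le h_{2n}$, independent of $k$. Choose $h_1$ larger than $h(\Omega(R),R)$ and than the diameter of $Y(H)/H$. Given $h_j$, put
\[
s_j=3h_j+6R+2,\qquad h_{j+1}=\max\{h_j,\ h(\Omega(3h_j),s_j)\}.
\]
Take $k$ large enough for these finitely many applications of Lemma~\ref{lem:uniform}. Call a subspace of real dimension $j$ \emph{small} if it is $h_j$-small. Every small subspace lies in a maximal one. Let $\cY$ consist of the maximal small subspaces and the horoballs of $\cB(3h_{2n}+3R+1)$. Then~(1) holds, and so does~(2) whenever one of the two members is a horoball.

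Suppose that $Y\ne Y'$ are maximal small subspaces at distance at most $3R$, and let $j$ be the larger of their dimensions. Neither contains the other, so $j<2n$. Choose $x\in Y$ within $3R+1$ of a point of $Y'$. Then $x\in\Gamma_0\Omega(3h_j)$, and $\Gamma_k(x,s_j)$ contains the stabilisers of both $Y$ and $Y'$. By Lemma~\ref{lem:uniform}, both lie in an $h_{j+1}$-small subspace. That subspace has dimension at least $j+1$, so it is small. This contradicts maximality and proves~(2).

In particular a small subspace lies in a unique member of $\cY$, and any subgroup of $\Gamma_k$ that preserves the former also preserves the latter. Now let $x\in D$. If $x$ lies in a member of $\cB(R)$, then $\Gamma_k(x,R)$ preserves the concentric horoball in $\cY$. Otherwise $x\in\Gamma_0\Omega(R)$, and $\Gamma_k(x,R)$ is finite or preserves an $h_1$-small subspace. This proves~(3).

Finally, $Y(H)$ is small, so $H$ preserves the member $Y$ of $\cY$ that contains it. Fix $y\in Y(H)$ independently of $k$. The stabiliser of $Y$ is generated by elements moving $y$ at most $3h_{2n}$. There are only finitely many such elements in $\Gamma_0$, and for large $k$ those that belong to $\Gamma_k$ belong to $H$. This proves~(4).
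\end{proof}

\subsection{Coning off}\label{subsect:coning}

\begin{theorem}\label{thm:injective}
If $H$ satisfies {\rm(H1)} and {\rm(H2)}, then $H\cap\Psi(\Gamma_k)=\Phi(H)$ for all sufficiently large $k$.
\end{theorem}

\begin{proof}
For a family $\cY$ of convex subsets of $D$, let $X(\cY)$ be the graph whose vertices are the points of $D$, two points being joined if they are at distance at most $1$ or lie in a common member of $\cY$. The graph $X(\emptyset)$ is hyperbolic, and convex subsets of $D$ are uniformly quasiconvex in it. Coning off a family of uniformly quasiconvex subgraphs in this way preserves hyperbolicity, with a constant independent of the family~\cite[Proposition~2.6]{KR}. So there is a $\delta$ for which every $X(\cY)$ is $\delta$-hyperbolic.

Take $R=R(\delta)$ from Theorem~\ref{thm:localglobal}, and then $k$ and $\cY$ from Proposition~\ref{prop:family}. The group $\Gamma_k$ acts on $X=X(\cY)$. A path in $X$ between distinct members of $\cY$ contains a subpath between distinct members that uses only edges of $X(\emptyset)$. By~(2), distinct members are therefore more than $3R$ apart in $X$ too.

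We claim that for each $x\in D$, the elements of $\Gamma_k$ with $d_X(x,\gamma x)\le R$ generate a group that is finite or preserves a member of $\cY$. If $x$ is within distance $R$ in $D$ of a member $Y$, then such an element satisfies $d_X(Y,\gamma Y)\le3R$, so $\gamma Y=Y$. If there is no such member, then a path of length at most $R$ from $x$ uses only edges of $X(\emptyset)$. The group is then contained in $\Gamma_k(x,R)$, and~(3) applies.

This proves hypothesis~(a) of Theorem~\ref{thm:localglobal}. Together with fact~(i) of Section~\ref{sect:bounded}, it also shows that every bounded subgroup is finite or preserves a member of $\cY$.

Write $\Gamma_Y$ for the stabiliser of $Y\in\cY$ in $\Gamma_k$. Let $\cN$ be the union of the set of elements of finite order, the groups $\Gamma_Y$ for horoballs $Y\in\cY$, and the groups $\Phi(\Gamma_Y)$ for subspaces $Y\in\cY$. It is a conjugation-invariant set of bounded elements, and it generates $\Psi(\Gamma_k)$.

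Finite subgroups and stabilisers of horoballs are contained in $\cN$. If $Y\in\cY$ is a subspace, then an element of infinite order in $\Gamma_Y$ is loxodromic with axis in $Y$, so it preserves no other member of $\cY$. Hence $\cN\cap\Gamma_Y=\Phi(\Gamma_Y)$. So hypothesis~(b) holds as well.

By~(4), $H=\Gamma_Y$ for some subspace $Y\in\cY$. Its elements are bounded, and Theorem~\ref{thm:localglobal} gives $H\cap\Psi(\Gamma_k)=H\cap\cN=\Phi(H)$.
\end{proof}

\section{The fundamental group}\label{sect:pi1}

\subsection{The embedding theorem}\label{subsect:main}

We now combine Sections~\ref{sect:real} and~\ref{sect:level}.

\begin{theorem}\label{thm:main}
Let $G$ be a finitely presented group. Write $G=\pi_1(K)$ with $K$ as in Section~\ref{sect:real}, and let $t$ be the number of triangles of $K$. Let $V$ be any Hermitian space of signature $(n,1)$ over an imaginary quadratic field $E$, with $n\ge6t+2$. Then there are a lattice $\cL\subset V$ and a congruence lattice $\Gamma<\SU(\cL)$, of level a power of $2$, such that $G$ embeds in each of
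\[
\pi_1(\BB^n/\Gamma),\qquad\pi_1\big((\BB^n/\Gamma)'\big),\qquad\pi_1\big((\BB^n/\Gamma)^*\big).
\]
In particular, $G$ embeds in the fundamental group of every smooth projective variety birational to $\BB^n/\Gamma$.
\end{theorem}

\begin{proof}
Take $L$ and $H$ as in Section~\ref{sect:real}, so that $N=3t$. Regard $L$ as a $\ZZ$-lattice with the form $\mathrm{Tr}_{F/\QQ}\ip xy$, which has signature $(2N+1,1)$. Extend this to a Hermitian form on $V_0=L\otimes_\ZZ E$. Hermitian spaces over $E$ are classified by their signature and their determinant modulo norms~\cite[Chapter~10]{Scharlau}. Since $\dim V>\dim V_0$, we can therefore write $V=V_0\perp V_1$ with $V_1$ positive definite.

Choose a lattice $\cL_1\subset V_1$ and put $\cL=(L\otimes_\ZZ\cO_E)\oplus\cL_1$. Let $\Orth(L)$ act on $\cL$, trivially on $\cL_1$. Each element has determinant $\mathrm N_{F/\QQ}(\pm1)=1$, so $H$ becomes a subgroup of $\Gamma_0=\SU(\cL)$.

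We check~(H1). An element of $\Gamma_0\cap\overline H$ is the identity on $\cL_1$ and preserves $\cL\cap(L\otimes\ZZ_2)=L$. On $L$ it is $\cO$-linear, preserves the form, and is congruent modulo $4$ to an element of $H$. By~\eqref{eq:H} it belongs to $H$.

We check~(H2). The eigenvalues of a parabolic element of $\Gamma_0$ on the $\ZZ$-module $\cL$ all have absolute value $1$, so they are roots of unity. Some power of it is therefore a unipotent element $u\ne1$. In signature $(n,1)$, the image of the last non-zero power $(u-1)^j$ is an isotropic $E$-line. So $(u-1)^j$ has rank $2$ over $\QQ$. On the other hand $2$ is inert in $F$, so $L\otimes\QQ_2$ is a vector space over the quadratic extension $F\otimes\QQ_2$ of $\QQ_2$. Any $g\in\overline H$ acts linearly over this field, so $(g-1)^j$ has even $\QQ_2$-rank on $L\otimes\QQ_2$. Its rank on $\cL\otimes\QQ_2$ is twice this, and is divisible by $4$. Hence $u$ is not conjugate to $g$.

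Let $\Gamma=H\Gamma_0(2^k)$ with $k$ large. By Theorem~\ref{thm:injective} the composite
\[
H/\Phi(H)\longrightarrow\Gamma/\Phi(\Gamma)\longrightarrow\pi_1\big((\BB^n/\Gamma)'\big)\longrightarrow\Gamma/\Psi(\Gamma)
\]
is injective. By Proposition~\ref{prop:real} the first group contains $G$. In view of~\eqref{eq:sandwich}, this proves the theorem.
\end{proof}

\subsection{Consequences}\label{subsect:consequences}

Higman~\cite{Higman} showed that there is a finitely presented group containing every finitely generated recursively presented group. Taking this group as $G$, we obtain the following.

\begin{corollary}\label{cor:universal}
There is an $n_0$ such that, for $n\ge n_0$, every non-uniform arithmetic lattice in $\SU(n,1)$ is commensurable with a congruence lattice $\Gamma$ for which the three groups in~\eqref{eq:sandwich} contain all finitely presented groups.
\end{corollary}

\begin{corollary}\label{cor:undecidable}
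Let $\Gamma$ be as in Corollary~\ref{cor:universal}. The fundamental group of a smooth projective model of $\BB^n/\Gamma$ has unsolvable word problem. It is not residually finite, not linear over any field and not virtually torsion free. Moreover, no algorithm decides whether a given matrix in $\Gamma$ is a product of elements of $\Gamma$ of finite order.
\end{corollary}

\begin{proof}
Solvability of the word problem, residual finiteness, linearity and virtual torsion-freeness all pass to finitely generated subgroups. Each of them fails for some finitely presented group. An algorithm as in the last sentence would solve the word problem in $\Gamma/\Phi(\Gamma)$.
\end{proof}

Since $H$ is trivial modulo $2$, the quotient $\Gamma/\Gamma_0(2^k)$ is a finite $2$-group. For large $k$ the toroidal compactification of $\BB^n/\Gamma_0(2^k)$ has a metric of non-positive curvature~\cite{HS}, so its fundamental group is torsion free and has solvable word problem. All the phenomena above therefore appear on dividing by this finite group.

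The torsion in $\Gamma$ and the large dimension are both essential to our argument. We do not know whether Corollary~\ref{cor:universal} has an analogue for neat lattices, or for $n=2$ if non-congruence lattices are allowed.

\end{document}
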